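\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\varkappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\an}{\mathsf{a}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\i}{\mathbf{i}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Macdonald processes at fixed $q$ and $t$]
{Limit Shapes and Gaussian Fluctuations of Macdonald Processes at Fixed $q$ and $t$}
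\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a law of large numbers and a central limit theorem in the bulk of Macdonald processes whose parameters $q,t\in[0,1)$ are arbitrary and stay fixed. The results hold for balanced processes. This class contains the Macdonald--Plancherel processes, the volume-weighted Macdonald plane partitions, and the square $q$-Whittaker measures. First, we show that the limit shape is given by a thermodynamic Bethe ansatz equation, and that deviations from it have probability at most $e^{-cN^2}$. Second, we show that the fluctuations around the mean are jointly Gaussian along the process, with an explicit covariance. For Hall--Littlewood and $q$-Whittaker Plancherel processes and plane partitions, we identify the limit as a Gaussian free field whose stiffness varies in space and is determined by the dressed charge of the Bethe ansatz.
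\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Bethe ansatz and the bulk of Macdonald processes}

Orr and Petrov \cite{OP17} connected two sources of exact formulas in integrable probability: the Bethe ansatz for the stochastic higher spin six vertex model, and the difference operators acting on Macdonald processes \cite{BC14}. They identified the height function of the vertex model with the last row of a random $q$-Whittaker partition, and asked for a fuller unification of the two methods.

In that work, and in the asymptotic theory around it \cite{FV15}, \cite{Bor18}, \cite{Dim18}, \cite{IMS22}, a Macdonald random partition is observed at its edge. Much less is known about the rest of the Young diagram. Consider the basic regime in which the diagram has of order $N$ rows and of order $N$ columns. Its limit shape and global fluctuations have been found in two situations.
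\begin{itemize}
\item For $q=t$ the model is a system of free fermions. Here one has the limit shapes of \cite{LS77}, \cite{VK77}, \cite{OR03}, Kerov's central limit theorem \cite{IO02}, and the Gaussian free field \cite{BF14}.
\item The parameters may be sent to $1$, before or together with $N$. See \cite{BG15}, \cite{DF16}, \cite{Mol23}, \cite{Ahn20}, \cite{BCF18}.
\end{itemize}
For fixed $q\ne t$, stationary measures on a torus were constructed in \cite{CT16}, but to our knowledge even the existence of a limit shape has been open. The difference operators do not help directly. Their eigenvalues are symmetric functions of the numbers $q^{\la_i}t^{n-i}$, so they detect only extremal rows or rare events. The model is an interacting tiling model, and for such models bulk results are scarce. Recent ones, for the six vertex model, are the limit shape of alternating sign matrices \cite{BuO26} and the Gaussian free field in the flat state \cite{DKLM26}.

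We find the limit shape and the fluctuations for all fixed $q,t\in[0,1)$, for the class of balanced processes defined below. The answer is an equation of Bethe ansatz type, although the proof does not diagonalize any transfer matrix.

\subsection{Limit shape}

Fix $q,t\in[0,1)$ and put
\[
\ka_m=\frac{1-t^m}{1-q^m},\qquad m\ge1 .
\]
We identify a specialization $\rho$ of the algebra of symmetric functions with the sequence of its power sums $\rho_m=p_m(\rho)$. Two Macdonald nonnegative specializations define the Macdonald measure
\begin{equation}\label{measure}
\mathbf M_{\rho,\tilde\rho}(\la)=P_\la(\rho)\,Q_\la(\tilde\rho)\,
\exp\Bigl(-\sum_{m\ge1}\frac{\ka_m}{m}\rho_m\tilde\rho_m\Bigr).
\end{equation}
A family of sequences $\rho^N$ is called \emph{regular with limit $\rho$} if
\[
\rho^N_m/N\to\rho_m\quad\text{for every $m$},
\qquad |\rho_m^N|\le CN\vartheta^m\quad\text{for some $C>0$, $\vartheta\in(0,1)$}.
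\]

For complex sequences in $\ell^2$ set $(u,u')=\sum_{m\ge1}\ka_mu_m\overline{u'_m}$ and $\|u\|^2=(u,u)$. Integrals and convolutions on the circle $\R/2\pi\Z$ are taken with respect to $dk/2\pi$. For a real function $w$ on the circle, call $\int w$ its \emph{mass}, and let $\hat w=(\hat w_m)_{m\ge1}$, where $\hat w_m=\int w(k)e^{\i mk}$. Given $\rho\in\ell^2$ and $r>0$, let
\begin{equation}\label{variational}
w_r\ \text{be the minimizer of}\ \|\rho-\hat w\|\ \text{among nonnegative $w\in L^2$ of mass $r$},
\end{equation}
and define
\begin{equation}\label{v_and_s}
v(r;\rho)=\rho-\hat w_r,\qquad s(r;\rho)=\frac2r\Re\bigl(\hat w_r,v(r;\rho)\bigr).
\end{equation}
Finally, let $X_n(\la)=\sum_{i>n}\la_i$ be the number of boxes below row $n$. The \textbf{first main result} is the following.

\begin{theorem}\label{thm:shape}
Let $\rho^N$ and $\tilde\rho^N$ be regular families of nonnegative specializations with the same limit $\rho$, and let $\la$ have law $\mathbf M_{\rho^N,\tilde\rho^N}$. For all $r,\eps>0$ there is $c>0$ such that, for large $N$, with probability at least $1-e^{-cN^2}$,
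\[
\bigl|N^{-1}\la_{\lfloor rN\rfloor}-s(r;\rho)\bigr|\le\eps,
\qquad
\bigl|N^{-2}X_{\lfloor rN\rfloor}(\la)-\|v(r;\rho)\|^2\bigr|\le\eps .
\]
\end{theorem}

Equivalently (Proposition \ref{prop:obstacle}), the limit curve consists of the pairs $(r,s)$ for which the equation
\begin{equation}\label{TBA}
w=\bigl(F-s-K*w\bigr)_+
\end{equation}
has a solution of mass $r$, where
\[
F(k)=2\Re\sum_{m\ge1}\ka_m\rho_me^{-\i mk},\qquad
K(k)=-1+2\sum_{m\ge1}\frac{q^m-t^m}{1-q^m}\cos mk .
\]
Equation \eqref{TBA} has the form of the zero temperature Yang--Yang equation for the dressed energy \cite{LL63}, \cite{YY69}. For $q=t$ it says that $r=\int(F-s+r)_+$, which gives the classical limit shapes. For $q=0$ the function $-K$ is the Poisson kernel, that is, the derivative of the phase of the scattering factor $(z-tz')/(tz-z')$. This is the scattering factor of the Bethe ansatz for the higher spin six vertex model. By transposition, the same kernel governs the columns of $q$-Whittaker partitions.

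\subsection{Gaussian fluctuations}

Consider specializations $A^i,B^i$, $1\le i\le\ell$, such that $A^1$, $A^{i+1}-A^i$, $B^i-B^{i+1}$ and $B^\ell$ are nonnegative. The Macdonald process \cite{BC14} gives the sequence $(\la^1,\dots,\la^\ell)$ probability proportional to
\begin{equation}\label{process}
P_{\la^1}(A^1)\prod_{i=1}^{\ell-1}\Bigl(\sum_\mu Q_{\la^i/\mu}(B^i-B^{i+1})\,
P_{\la^{i+1}/\mu}(A^{i+1}-A^i)\Bigr)\,Q_{\la^\ell}(B^\ell).
\end{equation}
We call the process \emph{balanced} if there are numbers $\tau_1\le\dots\le\tau_\ell$ and specializations $\rho^i$ with
\begin{equation}\label{balanced}
A^i_m=e^{m\tau_i}\rho^i_m,\qquad B^i_m=e^{-m\tau_i}\rho^i_m .
\end{equation}
By homogeneity, $\la^i$ then has law $\mathbf M_{\rho^i,\rho^i}$. The \textbf{second main result} describes the joint fluctuations.

\begin{theorem}\label{thm:CLT}
Consider balanced Macdonald processes depending on $N$, such that $\tau_i^N\to\tau_i$ and each family $\rho^{i,N}$ is regular with limit $\rho^i$. Then the random variables
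\[
N^{-1}\bigl(X_{\lfloor rN\rfloor}(\la^i)-\EE X_{\lfloor rN\rfloor}(\la^i)\bigr),
\qquad r>0,\quad 1\le i\le\ell,
\]
converge in finite-dimensional distributions to a centered Gaussian family $\xi_i(r)$ with
\begin{equation}\label{covariance}
\EE\,\xi_i(r)\,\xi_j(r')=\sum_{m\ge1}m\,\ka_m\,e^{-m|\tau_i-\tau_j|}\,v_m(r;\rho^i)\,v_m(r';\rho^j).
\end{equation}
\end{theorem}

\subsection{Plane partitions and the Gaussian free field}

Every Macdonald process built from Plancherel specializations is balanced. So is Vuleti\'c's volume-weighted measure on plane partitions \cite{Vul09}, for which we obtain the whole three-dimensional limit shape (Corollary \ref{cor:plane}). For both models with $q=0$ or $t=0$, we show that \eqref{covariance} is the covariance of a Gaussian free field with energy proportional to $\int Z^{-2}|\nabla h|^2$, where $Z$ is the dressed charge (Proposition \ref{prop:GFF}). Free fields with variable stiffness were predicted for inhomogeneous Bethe ansatz systems in the physics papers \cite{BD18}, \cite{GBDJ19}.

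The balance assumption is a real restriction. Theorem \ref{thm:shape} covers the $q$-Whittaker measure of \cite{OP17} with $N$ variables and $N-1$ geometric steps. It does not cover a macroscopic number of additional Bernoulli steps, nor the measure describing the continuous time $q$-TASEP. See Section \ref{sub:remarks}.

\subsection{Method and outline}

In Section \ref{sec:Fock} we write Macdonald measures in terms of coherent states. This point of view goes back to the operator formalism for Schur processes \cite{OR03}, and was used for Jack measures in \cite{Mol23}. In Section \ref{sec:obstacle} we study the problem \eqref{variational}.

Section \ref{sec:shape} contains the main new observation: $X_n$ is dominated by a shifted degree operator, for every shift given by $n$ points of the unit disk. There is a transposed bound for columns. Convex duality shows that the two bounds match, which proves Theorem \ref{thm:shape}.

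In Section \ref{sec:CLT} we prove Theorem \ref{thm:CLT}. We show that an energy sum rule is saturated by one-boson states, in the spirit of Feynman's argument for phonons \cite{Fey54}. Section \ref{sec:examples} contains the applications.

\section{Macdonald measures and coherent states}\label{sec:Fock}

This section fixes notation and recalls standard facts. The reference for symmetric functions is \cite[Ch.~VI]{Mac95}.

\subsection{Fock space}

Let $\F$ be the completion of $\C[p_1,p_2,\dots]$ with respect to the Macdonald scalar product, taken antilinear in the first argument. The vectors $|\la\rangle=P_\la/\langle P_\la,P_\la\rangle^{1/2}$ form an orthonormal basis. A function of $\la$ acts on $\F$ diagonally in this basis. The operator of multiplication by $p_m$ is denoted by $\an_m^*$. Its adjoint is $\an_m=(m/\ka_m)\,\partial/\partial p_m$, and the degree operator is
\[
\LL=\sum_{m\ge1}\ka_m\an_m^*\an_m,\qquad \LL|\la\rangle=|\la|\,|\la\rangle .
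\]

Let $\rho$ be a complex sequence with $\sum|\rho_m|^2/m<\infty$. The Cauchy identity reads
\[
\Pi_\rho:=\exp\Bigl(\sum_m\frac{\ka_m}{m}\rho_mp_m\Bigr)=\sum_\la Q_\la(\rho)P_\la .
\]
The unitary Weyl operators $D_\rho=\exp\sum_m\frac{\ka_m}{m}(\rho_m\an_m^*-\bar\rho_m\an_m)$ satisfy
\begin{equation}\label{Weyl}
D_\rho^*\an_mD_\rho=\an_m+\rho_m,\qquad
D_\rho\Pi_\sigma=\exp\Bigl(-\sum_m\frac{\ka_m}{m}\bigl(\tfrac12|\rho_m|^2+\bar\rho_m\sigma_m\bigr)\Bigr)\Pi_{\rho+\sigma}.
\end{equation}
The \emph{coherent state} $\psi_\rho=D_\rho1$ is the normalization of $\Pi_\rho$. It defines a probability measure
\[
\PP_\rho(\la)=|\langle\la|\psi_\rho\rangle|^2 ,
\]
whose expectation we denote by $\EE_\rho$. For a nonnegative specialization $\rho$ we have $\PP_\rho=\mathbf M_{\rho,\rho}$. Complex $\rho$ will be needed in Section \ref{sec:CLT}.

Define the \emph{shifted degree operator}
\[
\LL_\sigma=D_\sigma\LL D_\sigma^*=\sum_m\ka_m(\an_m-\sigma_m)^*(\an_m-\sigma_m).
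\]
Its distribution in the state $\psi_\rho$ is that of $\LL$ in the state $\psi_{\rho-\sigma}$. Hence its mean is $\|\rho-\sigma\|^2$, and
\begin{equation}\label{Laplace}
\log\langle\psi_\rho,e^{\theta\LL_\sigma}\psi_\rho\rangle
=\sum_m\ka_m|\rho_m-\sigma_m|^2\,\frac{e^{\theta m}-1}{m}.
\end{equation}
When $\rho$ decays exponentially, $|\la|$ has an exponential moment under $\PP_\rho$. This justifies the computations with unbounded operators applied to $\psi_\rho$ below.

\subsection{Balanced processes}

\begin{lemma}\label{lem:transfer}
For a balanced process and bounded functions $f_i$, put $\tilde f_i=D_{\rho^i}^*f_iD_{\rho^i}$. Then
\[
\EE\prod_{i=1}^\ell f_i(\la^i)=\bigl\langle1,\;\tilde f_\ell\,e^{-(\tau_\ell-\tau_{\ell-1})\LL}\,\tilde f_{\ell-1}\cdots e^{-(\tau_2-\tau_1)\LL}\,\tilde f_1\,1\bigr\rangle .
\]
\end{lemma}

\begin{proof}
Let $\Gamma_i$ be the substitution $p_m\mapsto p_m+B^i_m-B^{i+1}_m$, followed by multiplication by $\Pi_{A^{i+1}-A^i}$. By the definition of skew functions, the $i$th factor in the product in \eqref{process} is the coefficient of $Q_{\la^{i+1}}$ in $\Gamma_iQ_{\la^i}$. So the expectation is proportional to $\langle\Pi_{B^\ell},f_\ell\Gamma_{\ell-1}\cdots\Gamma_1f_1\Pi_{A^1}\rangle$.

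By \eqref{balanced}, $\Pi_{A^1}=e^{\tau_1\LL}\Pi_{\rho^1}$ and $\Pi_{B^\ell}=e^{-\tau_\ell\LL}\Pi_{\rho^\ell}$. Put $R=e^{\tau_i-\tau_{i+1}}$. The operator $e^{-\tau_{i+1}\LL}\Gamma_ie^{\tau_i\LL}$ sends $\Pi_\sigma$ to
\[
\exp\Bigl(\sum_m\frac{\ka_m}m\sigma_m(\rho^i_m-R^m\rho^{i+1}_m)\Bigr)\Pi_{\sigma'},
\qquad \sigma'_m=\rho_m^{i+1}+R^m(\sigma_m-\rho^i_m).
\]
By \eqref{Weyl}, $D_{\rho^{i+1}}R^{\LL}D_{\rho^i}^*$ acts in the same way, up to a factor independent of $\sigma$. Expanding in $\sigma$ shows that the two matrices are proportional. This proves the formula up to a constant, and taking $f_i\equiv1$ shows that the constant is $1$.
\end{proof}

\section{The obstacle problem}\label{sec:obstacle}

Here we collect the properties of \eqref{variational} that will be used. Let $\mathcal C_r$ be the set of all $\hat w$ with $w\in L^2$ nonnegative and of mass $r$. The numbers $\ka_m$ are bounded away from $0$ and $\infty$, so $\mathcal C_r$ is closed and convex for the norm $\|\cdot\|$. Thus $w_r$ exists and is unique, and $\hat w_r$ is the projection of $\rho$ onto $\mathcal C_r$.

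\begin{proposition}\label{prop:obstacle}
Fix $\rho\in\ell^2$ and $r>0$. Write $w=w_r$, $v=v(r;\rho)$ and $s=s(r;\rho)$.
\begin{enumerate}
\item There is a nonnegative $w^\circ\in L^2$ of mass $s$ such that $ww^\circ=0$ and $\hat w^\circ_m=-\ka_mv_m$.
\item We have $\|\rho\|^2=\|\hat w\|^2+\|v\|^2+rs$.
\item The pair $(w,s)$ is the only solution of \eqref{TBA} with $w\in L^2$ of mass $r$.
\item The functions $w_r$ and $s(r;\rho)$ are locally Lipschitz in $(r,\rho)\in(0,\infty)\times\ell^2$. If $\rho$ is real, then so is $v$.
\item If $\rho$ decays exponentially, then $\sum m^2|v_m|^2<\infty$ and
\begin{equation}\label{saturation}
\sum_mm^2\ka_m|v_m|^2=\Re\sum_mm^2\ka_m\bar\rho_mv_m .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g(k)=2\Re\sum_m\ka_mv_me^{-\i mk}$. This function has mass zero, and $\int g\tilde w=2\Re(\hat{\tilde w},v)$ for every real $\tilde w\in L^2$. The projection is characterized by the inequality
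\[
\int g\tilde w\le\int gw=rs\qquad\text{for all $\tilde w\ge0$ of mass $r$}.
\]
This holds if and only if $g\le s$ almost everywhere, with equality on $\{w>0\}$. So $w^\circ=s-g$ satisfies (1). Claim (2) follows from $\rho=\hat w+v$ and the definition of $s$.

Comparing Fourier coefficients gives $g=F-w-K*w$. Hence
\[
w-w^\circ=G,\qquad G:=F-s-K*w .
\]
The conditions $w,w^\circ\ge0$ and $ww^\circ=0$ say exactly that $w=G_+$ and $w^\circ=G_-$. Conversely, a solution of \eqref{TBA} satisfies the inequality characterizing the projection. This proves (3).

Since $\mathcal C_r=r\,\mathcal C_1$, the sequence $\hat w_r/r$ is the projection of $\rho/r$ onto $\mathcal C_1$. Projections are $1$-Lipschitz, which gives the first part of (4). For real $\rho$, uniqueness makes $w$ even, so $v$ is real.

In (5) the functions $F$ and $K$ are smooth, and hence so is $G$. Therefore $w=G_+$ and $w^\circ=G_-$ are Lipschitz, and the product of their derivatives vanishes almost everywhere. By Parseval's identity, $\sum m^2|v_m|^2<\infty$ and $\Re\sum_mm^2\ka_m\overline{\hat w_m}\,v_m=0$. This is \eqref{saturation}.
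\end{proof}

\section{Comparison of operators and the limit shape}\label{sec:shape}

In this section we prove Theorem \ref{thm:shape}. Along with $X_n$ we use $Y_n(\la)=\sum_i(\la_i-n)_+$, the number of boxes to the right of column $n$.

\subsection{Domination by shifted degree operators}

For points $z=(z_1,\dots,z_n)$ of the open unit disk, put
\[
\sigma(z)_m=\sum_{i=1}^nz_i^m,\qquad \sigma^\circ(z)_m=-\ka_m^{-1}\sum_{i=1}^nz_i^m .
\]

\begin{proposition}\label{prop:domination}
For every such $z$ and every integer $d\ge0$, the spectral projections satisfy
\[
\one\{\LL_{\sigma(z)}\le d\}\le\one\{X_n\le d\},\qquad
\one\{\LL_{\sigma^\circ(z)}\le d\}\le\one\{Y_n\le d\}.
\]
Consequently, in any state, $X_n$ is stochastically dominated by $\LL_{\sigma(z)}$, and $Y_n$ by $\LL_{\sigma^\circ(z)}$.
\end{proposition}

\begin{proof}
By \eqref{Weyl}, $D_\sigma$ sends a polynomial $f(p_1,p_2,\dots)$ to $\psi_\sigma\cdot f(p_1-\bar\sigma_1,p_2-\bar\sigma_2,\dots)$. So the range of $\one\{\LL_\sigma\le d\}$ consists of the vectors $f\,\Pi_\sigma$ with $\deg f\le d$. By the Pieri rule, $fP_\mu$ is a linear combination of functions $P_\la$ with $\la\supseteq\mu$ and $|\la/\mu|\le d$.

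The expansion $\Pi_{\sigma(z)}=\sum_\mu Q_\mu(z_1,\dots,z_n)P_\mu$ involves only $\mu$ with at most $n$ rows. Hence $f\,\Pi_{\sigma(z)}$ involves only $\la$ with $X_n(\la)\le d$.

Next, $\Pi_{\sigma^\circ(z)}=\prod_{i=1}^n\sum_{j\ge0}(-z_i)^je_j$, where the $e_j$ are the elementary symmetric functions. Multiplication by $e_j$ adds a vertical strip, so this product involves only $\mu$ with at most $n$ columns. Hence $f\,\Pi_{\sigma^\circ(z)}$ involves only $\la$ with $Y_n(\la)\le d$.
\end{proof}

\begin{corollary}\label{cor:upper}
Let $\rho^N$ be a regular family of complex sequences with limit $\rho$. Fix $r>0$, and let $w,v,s$ be as in Proposition \ref{prop:obstacle}. For each $\eps>0$ there is $c>0$ such that, for large $N$, with $\PP_{\rho^N}$-probability at least $1-e^{-cN^2}$,
\[
X_{\lfloor rN\rfloor}\le N^2(\|v\|^2+\eps),\qquad
Y_{\lfloor sN\rfloor}\le N^2(\|\hat w\|^2+\eps),\qquad
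|\la|\ge N^2(\|\rho\|^2-\eps).
\]
Moreover, $\limsup N^{-2}\,\EE_{\rho^N}X_{\lfloor rN\rfloor}\le\|v\|^2$.
\end{corollary}

\begin{proof}
Choose $\lfloor rN\rfloor$ angles $k_i$ such that $N^{-1}\sum_i\delta_{k_i}$ converges weakly to $w\,dk/2\pi$. Fix $\varsigma\in(0,1)$ and put $z_i=\varsigma e^{\i k_i}$. The family $\sigma(z)$ is regular with limit $(\varsigma^m\hat w_m)$. By \eqref{Laplace} and dominated convergence, for small $\theta$,
\[
\lim_{N\to\infty}N^{-2}\log\langle\psi_{\rho^N},e^{\theta\LL_{\sigma(z)}}\psi_{\rho^N}\rangle
=\theta\sum_m\ka_m|\rho_m-\varsigma^m\hat w_m|^2+O(\theta^2).
\]
The sum on the right is also the limit of $N^{-2}$ times the mean of $\LL_{\sigma(z)}$, and it tends to $\|v\|^2$ as $\varsigma\to1$. Choose first $\varsigma$ close to $1$ and then $\theta>0$ small. Markov's inequality and Proposition \ref{prop:domination} give both claims about $X$.

For $Y$, use $\lfloor sN\rfloor$ angles distributed according to $w^\circ$. By Proposition \ref{prop:obstacle}(1), the family $\sigma^\circ(z)$ is regular with limit $(\varsigma^mv_m)$. Since $\rho-v=\hat w$, the same argument applies. The bound on $|\la|$ follows from \eqref{Laplace} with $\sigma=0$ and $\theta<0$.
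\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}

We first work under $\PP_{\rho^N}$. For all integers $n,n'\ge0$ and every partition,
\begin{equation}\label{defect}
X_n+Y_{n'}-|\la|+nn'=\sum_{i\le n}(n'-\la_i)_++\sum_{i>n}(\la_i-n')_+ .
\end{equation}
Take $n=\lfloor rN\rfloor$ and $n'=\lfloor s(r;\rho)N\rfloor$. By Corollary \ref{cor:upper} and Proposition \ref{prop:obstacle}(2), for any $\eta>0$ the left-hand side is at most $\eta N^2$, outside an event of probability $e^{-cN^2}$. The right-hand side is nonnegative, so $X_n\ge|\la|-nn'-Y_{n'}$. Together with Corollary \ref{cor:upper}, this gives the assertion about $X$.

Now fix a small $\delta>0$ and apply \eqref{defect} with $r-\delta$ in place of $r$. If $\la_{\lfloor rN\rfloor}>(s(r-\delta;\rho)+\delta)N$, then the last sum in \eqref{defect} is at least $\delta^2N^2/2$. Similarly, apply \eqref{defect} with $r+\delta$. If $\la_{\lfloor rN\rfloor}<(s(r+\delta;\rho)-\delta)N$, then the first sum is at least $\delta^2N^2/2$. Both events therefore have probability at most $e^{-cN^2}$. Continuity of $s$ gives the assertion about $\la_{\lfloor rN\rfloor}$.

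Finally, for any set $\mathcal E$ of partitions, the Cauchy--Schwarz inequality gives
\[
\mathbf M_{\rho^N,\tilde\rho^N}(\mathcal E)
=\frac{\langle\one_{\mathcal E}\Pi_{\rho^N},\Pi_{\tilde\rho^N}\rangle}{\langle\Pi_{\rho^N},\Pi_{\tilde\rho^N}\rangle}
\le\PP_{\rho^N}(\mathcal E)^{1/2}\exp\Bigl(\sum_m\frac{\ka_m}{2m}(\rho^N_m-\tilde\rho^N_m)^2\Bigr).
\]
The last factor is $e^{o(N^2)}$, so the estimates carry over to $\mathbf M_{\rho^N,\tilde\rho^N}$. \qed

\section{Gaussian fluctuations}\label{sec:CLT}

We now prove Theorem \ref{thm:CLT}. We show that, near a large coherent state, the centered and rescaled operator $X_n$ acts as a linear combination of the $\an_m$ and $\an_m^*$. The first step is a locality property of $\an_m$.

\subsection{Cutting a partition between two rows}

Put $\varpi=\max(t,\frac12)$. Let $E(x)$ be the operator of multiplication by $\sum_jx^je_j$, viewed as a formal series in $x$.

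\begin{lemma}\label{lem:Pieri}
The entry $\langle\la|E(x)|\mu\rangle$ vanishes unless $\la/\mu$ is a vertical strip. In that case it equals
\[
x^{|\la/\mu|}\prod_{1\le i<j}\omega_{j-i}(\mu_i-\mu_j,\la_i-\la_j),
\]
where the $\omega_d(a,b)$ are positive, $\omega_d(a,a)=1$, and $|\log\omega_d(a,b)|\le C\varpi^d$ uniformly in $a,b\ge0$ with $|a-b|\le1$.
\end{lemma}

\begin{proof}
By the Pieri rule \cite[VI.(6.24)]{Mac95}, the entry is $x^{|\la/\mu|}\psi'_{\la/\mu}(b_\mu/b_\la)^{1/2}$, where $b_\la=\langle P_\la,P_\la\rangle^{-1}$. The coefficient $\psi'_{\la/\mu}$ is the product of the factors
\[
\frac{(1-q^{a}t^{d-1})(1-q^{a-1}t^{d+1})}{(1-q^{a}t^{d})(1-q^{a-1}t^{d})},
\qquad a=\mu_i-\mu_j\ge1,\quad d=j-i,
\]
over the pairs $i<j$ with $\la_i-\la_j=a-1$.

Let $f(u)=(tu;q)_\infty/(qu;q)_\infty$. Grouping the boxes of each row by leg length in \cite[VI.(6.19)]{Mac95} gives
\[
b_\la=\prod_{i\ge1}\Bigl(f(1)\prod_{j>i}\frac{f(q^{\la_i-\la_j}t^{j-i})}{f(q^{\la_i-\la_j}t^{j-i-1})}\Bigr),
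\]
with $0^0=1$. The function $f$ is smooth and positive on $[0,1]$. So in both formulas the factor of a pair of rows at distance $d$ has logarithm $O(\varpi^d)$.
\end{proof}

For $n\ge1$ write $\la^{\le}=(\la_1,\dots,\la_n)$ and $\la^{>}=(\la_{n+1},\la_{n+2},\dots)$. Define an isometry $\iota\colon\F\to\F\otimes\F$ by $\iota|\la\rangle=|\la^{\le}\rangle\otimes|\la^{>}\rangle$, and put
\[
\an_m^{\le}=\iota^*(\an_m\otimes1)\iota,\qquad \an_m^{>}=\iota^*(1\otimes\an_m)\iota .
\]

\begin{lemma}\label{lem:cut}
There are constants $C_m$, independent of $n$, which bound the norms of the operators
\[
\an_m-\an_m^{\le}-\an_m^{>},\qquad
[\an_m,X_n]-m\,\an_m^{>},\qquad
[[\an_m,X_n],X_n]-m^2\an_m^{>}.
\]
\end{lemma}

\begin{proof}
All constants in this proof may depend on $m$. Let $B=\an_m-\an_m^\le-\an_m^>$. Its entries $\langle\mu|B|\la\rangle$ vanish unless $\mu\subset\la$ and $|\la/\mu|=m$. Fix such a pair, and call row $i$ \emph{active} if $\la_i>\mu_i$. Let $g$ be the largest difference between consecutive active rows, with $g=0$ if there is only one. Let $d$ be the distance from $n+\frac12$ to the nearest active row.

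\smallskip\noindent
\emph{Step 1.} We have $\log E(x)=\sum_j(-1)^{j-1}x^j\an_j^*/j$. So $\langle\la|\an_m^*|\mu\rangle$ is a linear combination of the weights of the chains $\mu=\nu^0\subsetneq\dots\subsetneq\nu^l=\la$, with coefficients depending only on $l$ and $m$. The weight of a chain is the product of the corresponding entries of $E(1)$. There are $O(1)$ chains, and by Lemma \ref{lem:Pieri} each has weight $O(1)$.

We claim that
\begin{equation}\label{connected}
\langle\la|\an_m^*|\mu\rangle=O(\varpi^g).
\end{equation}
We may assume $g\ge2$. Split the active rows into two groups at a gap of size $g$. For $\mu\subseteq\nu\subseteq\la$, let $\nu'$ and $\nu''$ be obtained from $\mu$ by adding the boxes of $\nu/\mu$ in the first and in the second group, respectively. An inactive row separates the groups. Hence $\nu\mapsto(\nu',\nu'')$ identifies the interval $[\mu,\la]$ of Young's lattice with $[\mu,\la']\times[\mu,\la'']$.

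Let $E'$ and $E''$ be the restrictions of $E(x)$ to the two factors. By Lemma \ref{lem:Pieri}, the restriction of $E(x)$ to $[\mu,\la]$ agrees with $E'\otimes E''$ entry by entry, up to factors $1+O(\varpi^g)$. Indeed, only the pairs of rows with one member in each group contribute differently. The matrices $E'$ and $E''$ are unipotent, and
\[
\log(E'\otimes E'')=\log E'\otimes1+1\otimes\log E''
\]
has a zero entry at $(\la,\mu)$. This proves \eqref{connected}.

\smallskip\noindent
\emph{Step 2.} Suppose that all active rows are at most $n$. Then $\an_m^>$ has a zero entry at $(\mu,\la)$, and the intervals $[\mu,\la]$ and $[\mu^\le,\la^\le]$ are isomorphic. The weights of corresponding chains differ only through pairs made of an active row and a row $j>n$. So they differ by a factor $1+O(\varpi^d)$, and $\langle\mu|B|\la\rangle=O(\varpi^d)$. Applying \eqref{connected} to both pairs of partitions shows that this entry is also $O(\varpi^g)$.

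The case when all active rows exceed $n$ is the same. If there are active rows on both sides of the cut, then the entries of $\an_m^\le$ and $\an_m^>$ vanish and $g\ge d$. In all cases,
\[
\langle\mu|B|\la\rangle=O\bigl(\varpi^{\max(g,d)}\bigr).
\]

\smallskip\noindent
\emph{Step 3.} Let $h$ be the largest distance from an active row to $n+\frac12$. Then $h\le m\max(g,d)$. For fixed $\la$ there are $O((h+1)^m)$ choices of $\mu$ with a given $h$, and the same holds with $\la$ and $\mu$ exchanged. Hence the absolute row and column sums of $B$ are $O(1)$, and $B$ is bounded by the Schur test.

Taking a commutator with $X_n$ multiplies the entry at $(\mu,\la)$ by $X_n(\la)-X_n(\mu)\in[0,m]$. This factor is $0$ on the nonzero entries of $\an_m^\le$ and $m$ on those of $\an_m^>$. The Schur test applies again to the remaining terms.
\end{proof}

\subsection{Charges of the lower rows}

In this subsection and the next, $\rho^N$ is a regular family of complex sequences with limit $\rho$. We fix $r>0$ and write
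\[
n=\lfloor rN\rfloor,\qquad X=X_n,\qquad\psi=\psi_{\rho^N},\qquad v=v(r;\rho).
\]

\begin{proposition}\label{prop:charges}
For each $m$ we have $N^{-1}\langle\psi,\an_m^>\psi\rangle\to v_m$.
\end{proposition}

\begin{proof}
Put $u_m=\langle\psi,\an_m^\le\psi\rangle$ and $u'_m=\langle\psi,\an_m^>\psi\rangle$. Since $\an_m\psi=\rho_m^N\psi$, Lemma \ref{lem:cut} gives $u_m+u_m'=\rho^N_m+O(1)$ for each $m$. By the Cauchy--Schwarz inequality and Corollary \ref{cor:upper},
\[
\|u'\|^2\le\langle\iota\psi,(1\otimes\LL)\iota\psi\rangle=\EE_{\rho^N}X\le N^2(\|v\|^2+o(1)).
\]
Similarly $\|u\|^2\le\EE_{\rho^N}|\la|=O(N^2)$. Pass to a subsequence along which $u/N$ converges weakly in $\ell^2$ to some $u^\infty$. Then $u'/N$ converges weakly to $\rho-u^\infty$, and $\|\rho-u^\infty\|\le\|v\|$.

We claim that $u^\infty\in\mathcal C_r$. In the state $\iota\psi$, the first tensor factor is supported on partitions with at most $n$ rows, and for these $|\la|-n\le Y_1(\la)$. Apply Proposition \ref{prop:domination} in this factor, with a single point $z$. Taking expectations gives
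\[
\langle\LL\rangle-n\le\langle\LL_{\sigma^\circ(z)}\rangle
=\langle\LL\rangle+2\Re\sum_mu_m\bar z^m+\|\sigma^\circ(z)\|^2 .
\]
Cancel $\langle\LL\rangle$, divide by $N$, and pass to the limit. We get $r+2\Re\sum_mu_m^\infty\bar z^m\ge0$ for all $|z|<1$. So the $L^2$ function $r+2\Re\sum_mu^\infty_me^{-\i mk}$ has a nonnegative harmonic extension, and is therefore nonnegative. This proves the claim.

The only point of $\mathcal C_r$ within distance $\|v\|$ of $\rho$ is $\hat w_r$. Hence $\rho-u^\infty=v$ along every such subsequence.
\end{proof}

\subsection{The sum rule}

Define the self-adjoint operators
\[
T_N=N^{-1}D_{\rho^N}^*\bigl(X-\EE_{\rho^N}X\bigr)D_{\rho^N},
\qquad
\Phi(v)=\sum_m\ka_m(v_m\an_m^*+\bar v_m\an_m).
\]
The second is well defined because $\sum m|v_m|^2<\infty$.

\begin{proposition}\label{prop:sumrule}
The vectors $T_N1$ converge in norm to $\Phi(v)1$.
\end{proposition}

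\begin{proof}
The vectors $\chi_m=(\ka_m/m)^{1/2}p_m$ are orthonormal, and $\LL\chi_m=m\chi_m$. By Lemma \ref{lem:cut} and Proposition \ref{prop:charges},
\begin{equation}\label{oneboson}
\langle\chi_m,T_N1\rangle=N^{-1}(\ka_m/m)^{1/2}\langle\psi,[\an_m,X]\psi\rangle
\;\longrightarrow\;(m\ka_m)^{1/2}v_m=\langle\chi_m,\Phi(v)1\rangle .
\end{equation}

Next we compute the energy of $T_N1$. We have $\LL_{\rho^N}\psi=0$, and $X$ commutes with $\LL$. Therefore
\begin{equation}\label{energy}
\langle T_N1,\LL T_N1\rangle
=\frac{\langle\psi,[X,[\LL_{\rho^N},X]]\psi\rangle}{2N^2}
=\frac1{N^2}\Re\sum_m\ka_m\overline{\rho^N_m}\,\langle\psi,[[\an_m,X],X]\psi\rangle .
\end{equation}
By Lemma \ref{lem:cut} and Proposition \ref{prop:charges}, the $m$th term converges to $m^2\ka_m\bar\rho_mv_m$.

To dominate the sum, write $\an_m=\sum_{j=0}^mA_j$, where $A_j$ lowers $X$ by $j$. Then $[[\an_m,X],X]=\sum_jj^2A_j$. Each $A_j$ is a Fourier coefficient in $\theta$ of $e^{-\i\theta X}\an_me^{\i\theta X}$. Since $\ka_m\an_m^*\an_m\le\LL$ and $X$ commutes with $\LL$,
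\[
|\langle\psi,A_j\psi\rangle|\le\bigl(\EE_{\rho^N}|\la|/\ka_m\bigr)^{1/2}\le CN .
\]
So the $m$th term of \eqref{energy} is $O(m^3\vartheta^m)$, uniformly in $N$. Dominated convergence and \eqref{saturation} now give
\[
\langle T_N1,\LL T_N1\rangle\to\sum_mm^2\ka_m|v_m|^2 .
\]

By \eqref{oneboson}, the components of $T_N1$ along $\chi_1,\dots,\chi_M$ account for the first $M$ terms of this series. The remaining part of $T_N1$ is orthogonal to $1$, and $\LL\ge1$ on the orthogonal complement of $1$. So the upper limit of its squared norm is at most $\sum_{m>M}m^2\ka_m|v_m|^2$. Let $M\to\infty$.
\end{proof}

\begin{corollary}\label{cor:strong}
For every finitely supported complex sequence $\delta$ we have $T_N\psi_\delta\to\Phi(v)\psi_\delta$.
\end{corollary}

\begin{proof}
The family $\rho^N+\delta$ is regular with the same limit $\rho$, and $D_{\rho^N+\delta}$ equals $D_{\rho^N}D_\delta$ up to a phase. Apply Proposition \ref{prop:sumrule} to this family. We get $(T_N-c_N)\psi_\delta\to D_\delta\Phi(v)1$ for some constants $c_N$. By \eqref{Weyl}, $D_\delta\Phi(v)1=(\Phi(v)-c)\psi_\delta$ for a constant $c$. On the other hand,
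\[
\langle1,T_N\psi_\delta\rangle=\langle T_N1,\psi_\delta\rangle\to\langle1,\Phi(v)\psi_\delta\rangle .
\]
Since $\langle1,\psi_\delta\rangle\ne0$, it follows that $c_N\to c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:CLT}}

For each $i$, fix a finite real linear combination of the centered and rescaled variables attached to $\la^i$. Let $T_N^i$ be the corresponding combination of the operators $T_N$. Let $v^i$ be the corresponding combination of the real sequences $v(r;\rho^i)$. By Corollary \ref{cor:strong}, $T^i_N\to\Phi(v^i)$ on the span $\mathcal D$ of the vectors $\psi_\delta$ with $\delta$ finitely supported.

The space $\mathcal D$ is a core for $\Phi(v^i)$. To see this, note that $e^{\i\Phi(v)}=D_\sigma$ with $\sigma_m=\i mv_m$. So the span of all coherent states is dense and invariant under the group $e^{\i\theta\Phi(v^i)}$, and hence is a core \cite[Theorem VIII.11]{RS80}. Truncating $\delta$ approximates $\psi_\delta$ in the graph norm.

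For $\phi\in\mathcal D$ we have
\[
(T_N^i\pm\i)^{-1}(\Phi(v^i)\pm\i)\phi-\phi=(T_N^i\pm\i)^{-1}(\Phi(v^i)-T^i_N)\phi\to0 .
\]
Thus $T^i_N\to\Phi(v^i)$ in the strong resolvent sense. By Trotter's theorem \cite[Theorem VIII.21]{RS80}, $e^{\i T_N^i}\to e^{\i\Phi(v^i)}$ strongly.

Products of strongly convergent contractions converge strongly. By Lemma \ref{lem:transfer}, the joint characteristic function therefore tends to
\[
\bigl\langle1,e^{\i\Phi(v^\ell)}e^{-(\tau_\ell-\tau_{\ell-1})\LL}\cdots e^{\i\Phi(v^1)}1\bigr\rangle
=\exp\Bigl(-\frac12\sum_{i,j}\sum_mm\ka_me^{-m|\tau_i-\tau_j|}v^i_mv^j_m\Bigr),
\]
where the equality follows by repeated use of \eqref{Weyl}. This is the characteristic function of the Gaussian family \eqref{covariance}. \qed

\section{Plane partitions and the Gaussian free field}\label{sec:examples}

\subsection{Examples}

The Plancherel specialization with parameter $\gamma$ is the sequence $(\gamma,0,0,\dots)$. Let $A^i$ and $B^i$ be Plancherel with parameters $Nx_i$ and $Ny_i$, where the $x_i>0$ increase and the $y_i>0$ decrease. This process is balanced, with $e^{2\tau_i}=x_i/y_i$ and $\rho^i=(\sqrt{x_iy_i},0,0,\dots)$ in the limit. Theorems \ref{thm:shape} and \ref{thm:CLT} become the $(q,t)$-versions of the Logan--Shepp--Vershik--Kerov theorem and of Kerov's central limit theorem.

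Next, the homogeneous $q$-Whittaker measure of \cite{OP17} with no Bernoulli steps has $N$ variables equal to $1$ on one side and $N-1$ variables equal to $\nu\in(0,1)$ on the other. By homogeneity we may replace all of them by $\sqrt\nu$. So Theorem \ref{thm:shape} applies with $\rho_m=\nu^{m/2}$.

For a plane partition $\pi$, let $\pi^d$ be the partition formed by the entries $\pi_{ij}$ with $j-i=d$. Following \cite{Vul09}, give $\pi$ probability proportional to
\begin{equation}\label{Vuletic}
e^{-|\pi|/N}\prod_{d<0}P_{\pi^{d+1}/\pi^d}(1)\prod_{d\ge0}Q_{\pi^d/\pi^{d+1}}(1).
\end{equation}
For $u\in\R$ put $\rho(u)_m=e^{-m|u|/2}/m$.

\begin{corollary}\label{cor:plane}
Under \eqref{Vuletic}, for all $x,y>0$,
\[
N^{-1}\pi_{\lfloor xN\rfloor,\lfloor yN\rfloor}\to s\bigl(\min(x,y);\rho(y-x)\bigr)
\]
in probability. For nonzero $u_1<\dots<u_\ell$, Theorem \ref{thm:CLT} holds for the slices $\pi^{\lfloor u_iN\rfloor}$, with $\rho^i=\rho(u_i)$ and $\tau_i=u_i/2$.
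\end{corollary}

\begin{proof}
By homogeneity, the factor $e^{-|\pi|/N}$ can be removed by evaluating the skew function between $\pi^d$ and $\pi^{d+1}$ at $e^{-|d+1/2|/N}$. Summing geometric series shows that the slices form a balanced Macdonald process. The data attached to $\pi^d$ are
\[
\tau=\frac d{2N},\qquad \rho_m^N=\frac{e^{-m|d|/2N}}{2\sinh(m/2N)} .
\]
If $d/N\to u\ne0$, this family is regular with limit $\rho(u)$. This proves everything except the limit for $x=y$. For that case use $\pi_{i,i+d}\le\pi_{i,i}\le\pi_{i-d,i}$ with $d=\lfloor uN\rfloor$, let $u\downarrow0$, and apply Proposition \ref{prop:obstacle}(4).
\end{proof}

By Proposition \ref{prop:obstacle}(1), $s(r;\rho)=0$ exactly when $\rho\in\mathcal C_r$, that is, when
\[
r\ge r_{\max}:=-\min_k2\Re\sum_m\rho_me^{-\i mk}.
\]
For plane partitions this gives $r_{\max}=2\log(1+e^{-|u|/2})$ for all $q$ and $t$. It agrees with the boundary found for $q=0$ in \cite{Dim18}.

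\subsection{Identification of the free field}

Let $q=0$. Then $\ka_m=1-t^m$, and $-K$ is the Poisson kernel $\mathsf P(k)=\sum_{m\in\Z}t^{|m|}e^{\i mk}$. We assume that on each slice $F$ is strictly decreasing on $[0,\pi]$. This holds for the Plancherel processes and for plane partitions.

The case $t=0$ reduces to this one by transposition. Indeed, by \cite[VI.(5.1)]{Mac95} the transposed partitions form a Hall--Littlewood process with parameter $q$, for which $F(k)=2\sum_m(-1)^{m-1}\rho_m\cos mk$. This function is again strictly decreasing in both examples.

For $\theta\in(0,\pi)$ let $I=[-\theta,\theta]$. Convolution with $\mathsf P$ has norm less than $1$ on $L^2(I)$. So every smooth $g$ on the circle has a unique \emph{dressing} $g^\theta$, defined by
\[
g^\theta=g+\mathsf P*(\one_Ig^\theta).
\]
Write $1^\theta$ for the dressing of the constant function. Define the \emph{dressed charge} $Z$ and the functions $\phi_m$ by
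\[
Z(\theta)=1^\theta(\theta)\ge1,\qquad
\phi_m(\theta)=\int_I1^\theta(k)\cos mk\,\frac{dk}{2\pi}.
\]

\begin{proposition}\label{prop:GFF}
Under these assumptions the following hold.
\begin{enumerate}
\item On $(0,r_{\max})$ the function $s$ is strictly decreasing, and the support of $w_r$ is an arc $[-\theta,\theta]$. Regarding $\theta$ as a function of $s$, we have
\[
v_m(r;\rho)=\int_0^{s(r;\rho)}\phi_m(\theta(x))\,dx .
\]
\item The functions $\phi_m$, $m\ge1$, form an orthogonal basis of $L^2((0,\pi),Z^{-2}d\theta)$. Their squared norms are $(2\pi m^2\ka_m)^{-1}$, and
\[
-Z^2(Z^{-2}\phi_m')'=m^2\phi_m,\qquad\phi_m(0)=0 .
\]
\end{enumerate}
\end{proposition}

Part (2) is the eigenfunction decomposition of $-\nabla\cdot Z^{-2}\nabla$ on the strip $\{(\tau,\theta)\}=\R\times(0,\pi)$. The corresponding Green function is
\[
\mathcal G(\tau,\theta;\tau',\theta')=\pi\sum_{m\ge1}m\ka_me^{-m|\tau-\tau'|}\phi_m(\theta)\phi_m(\theta').
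\]
Let $\mathbf G$ be the Gaussian free field with covariance $\mathcal G/\pi$, and let $\theta_i$ be the function from part (1) for the $i$th slice. Comparing with \eqref{covariance}, we see that the limit in Theorem \ref{thm:CLT} has the same law as
\[
\xi_i(r)=\int_0^{s(r;\rho^i)}\mathbf G\bigl(\tau_i,\theta_i(x)\bigr)\,dx .
\]

\begin{proof}[Proof of Proposition \ref{prop:GFF}]
(1) The function $w_r$ maximizes $\int Fw-\frac12\int w^2+\frac12\int w(\mathsf P*w)$ among nonnegative functions of mass $r$. By the rearrangement inequality on the circle \cite{BT76}, this functional does not decrease when $w$ is replaced by its symmetric decreasing rearrangement. By uniqueness, $w_r$ is even and nonincreasing on $[0,\pi]$, and hence so is $\mathsf P*w_r$. Thus $G=F-s+\mathsf P*w_r$ is strictly decreasing on $[0,\pi]$.

For $0<r<r_{\max}$ both $G_+$ and $G_-$ have positive mass. So $G$ vanishes exactly at two points $\pm\theta$, with $0<\theta<\pi$. By Proposition \ref{prop:obstacle}(4) we may differentiate $w_r=G_+$ in $r$ almost everywhere. This gives $\dot w=\one_I(-\dot s+\mathsf P*\dot w)$, that is, $\dot w=-\dot s\,\one_I1^\theta$. As $\dot w$ has mass $1$, we get $\dot s<0$. Also $\dot v_m=\dot s\,\phi_m(\theta)$. Integrate from $r_{\max}$, where $v$ and $s$ vanish.

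(2) We use Krein's method \cite{Kre55}. Let $\mathsf R(\cdot,k')$ be the dressing of $\mathsf P(\cdot-k')/2\pi$. This is the resolvent kernel, and it is symmetric. Differentiating the equation for $g^\theta$, and integrating by parts in the second case, we obtain
\begin{align*}
\partial_\theta g^\theta&=\mathsf R(\cdot,\theta)g^\theta(\theta)+\mathsf R(\cdot,-\theta)g^\theta(-\theta),\\
\partial_kg^\theta&=(g')^\theta-\mathsf R(\cdot,\theta)g^\theta(\theta)+\mathsf R(\cdot,-\theta)g^\theta(-\theta).
\end{align*}
Consequently, for $f$ and $g$ both even or both odd,
\begin{equation}\label{Krein}
\frac d{d\theta}g^\theta(\theta)=(g')^\theta(\theta)+2\mathsf R(\theta,-\theta)g^\theta(-\theta),
\qquad
\frac d{d\theta}\int_Ifg^\theta\,\frac{dk}{2\pi}=\frac{f^\theta(\theta)g^\theta(\theta)}\pi .
\end{equation}

Let $S_m(\theta)$ and $C_m(\theta)$ be the values $g^\theta(\theta)$ for $g=\sin mk$ and $g=\cos mk$. The first identity in \eqref{Krein} gives $Z'=2\mathsf R(\theta,-\theta)Z$, and then
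\[
(ZS_m)'=mZC_m,\qquad(C_m/Z)'=-mS_m/Z .
\]
The second gives $\phi_m'=ZC_m/\pi$. Hence $\phi_m=ZS_m/(\pi m)$, and the differential equation follows.

On odd functions, convolution with $\mathsf P$ has norm at most $t<1$. So the dressing of odd functions extends continuously to $\theta=\pi$, where it divides $\sin mk$ by $\ka_m$. Integrating the second identity in \eqref{Krein} over $(0,\pi)$ gives
\[
\int_0^\pi S_mS_{m'}\,d\theta=\frac{\pi}{2\ka_m}\,\delta_{mm'} .
\]
This proves orthogonality and the formula for the norms. Finally, on odd functions the map $g\mapsto(\theta\mapsto g^\theta(\theta))$ is the identity plus a Volterra operator with bounded kernel. It is therefore invertible on $L^2(0,\pi)$. The sines are complete, so the $S_m$ are complete as well.
\end{proof}

\subsection{Extensions and remarks}\label{sub:remarks}

\subsubsection{Unbalanced measures}
Our proofs use that the probability of $\la$ is the squared modulus of a coefficient of a single vector. Suppose the two specializations have different limits even after rescaling. Then the Cauchy--Schwarz step at the end of Section \ref{sec:shape} loses a factor $e^{cN^2}$, and the argument fails. We expect \eqref{TBA} to remain valid on a circle whose radius depends on $r$, but we have not proved this.

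\subsubsection{Other parameters}
For $q$ and $t$ both positive and distinct, Theorem \ref{thm:CLT} gives the covariance explicitly, but we do not identify it with a Green function. The missing input is that the support of $w_r$ is a single arc. We also do not treat local statistics, or the fluctuations of the central slice of a plane partition.

\end{document}
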